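\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title{Cutoff for Random Reversals and Other Cut-and-Paste Shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{cut-and-paste shuffle} cuts a deck of $n$ cards at $k$ uniformly chosen places and reassembles the packets by a rule that does not depend on $n$. Examples are random reversals, the pancake shuffle, and the shuffle of Borel and Ch\'eron. These are not constant on conjugacy classes, and no formula for their spectra is known. We show that approximate eigenvectors can be lifted from $n-1$ cards to $n$ by gluing two cards together, and that this gives asymptotically sharp eigenvalue bounds. We deduce that every reversible, ergodic shuffle of this kind which breaks all of its cuts has a total variation cutoff at time $(n/k)\log n$, with a window of order $n$ and an explicit Poisson profile. In particular, random reversals mix at time $\frac12 n\log n$, which closes the gap between the bounds proved by Durrett in 2003.
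\end{abstract}

\begin{quotation}
\noindent Keywords and phrases:\\
\textsc{Mixing time; Cutoff phenomenon; Limit profile; Random reversals; Pancake graph; Lifting eigenvectors}
\end{quotation}

\section{Introduction}

Many ways of mixing cards move whole packets at a time: the deck is cut in a few places and the pieces are put back in a new order, some of them perhaps upside down. Borel and Ch\'eron \cite{BC} proposed the shuffle in which a random packet is pulled out and dropped on top. Diaconis and Saloff-Coste \cite{DSC} showed, by comparison with random transpositions \cite{DS}, that it mixes $n$ cards in order $n\log n$ steps. In the \emph{random reversal shuffle} a random packet is reversed where it lies. This is the basic model for the rearrangement of genes by chromosomal inversions, and Durrett \cite{Durrett} proved that its mixing time is asymptotically between $\frac12n\log n$ and $2n\log n$. Its one-sided version, in which the reversed packet always starts at the top of the deck, is the \emph{pancake shuffle}.

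The spectral gaps of the pancake and reversal shuffles were found by Cesi \cite{Cesi} and by Chung and Tobin \cite{CT}. Reversals of restricted length are studied in \cite{Durrett,CCM,Morris}, and the overhand shuffle, where the number of cuts is proportional to $n$, in \cite{Jiang}. To our knowledge the leading constant in the mixing time, and the existence of a cutoff, have remained open for all three of the shuffles above. The difficulty is that a single step moves a positive fraction of the cards while separating only a bounded number of neighbours. Characters do not diagonalise such a walk, and comparison with transpositions loses a constant factor.

In this paper we answer both questions for a class of shuffles containing these three. We keep track of which cards touch, so we begin with some terminology.

Let $q\in\{1,2\}$. Write $G_n$ for the symmetric group if $q=1$, and for the group of signed permutations if $q=2$. Its $q^nn!$ elements are the \emph{arrangements} of the deck. Card $i$ has two \emph{faces}, $i^+$ and $i^-$. In the arrangement $\id$ it is $i$th from the top with $i^+$ upwards, and when $q=1$ no card is ever turned over. We add an immovable card $0$, whose face $0^-$ rests on top of the deck and whose face $0^+$ supports it from below, so that the $n+1$ cards form a circle. For $0\le g\le n$, \emph{gap} $g$ is the place with $g$ of the $n$ cards above it. The two faces which touch in a gap form a \emph{contact}. An arrangement is determined by its $n+1$ contacts.

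\begin{defn}\label{def:shuffle}
Fix $k\ge1$. For a \emph{closed} shuffle call the gaps $0,\dots,n$ \emph{active} and put $r=k-1$. For an \emph{open} shuffle call the gaps $1,\dots,n$ active and put $r=k$. Suppose that $r\ge1$, and fix a probability measure $\nu$ on $G_r$.

In one step of the \emph{cut-and-paste shuffle} $P_n$, we cut the deck at $k$ distinct active gaps chosen uniformly at random, and in the open case also at gap $0$. Between these $r+1$ cuts lie $r$ packets. We sample $\rho$ from $\nu$, and reorder and turn over the packets as $\rho$ does a deck of $r$ cards. The shuffle is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\nu(\rho)=\nu(\rho^{-1})$ for all $\rho$;
\item[(A2)] no $\rho$ in the support of $\nu$ has a contact in common with $\id\in G_r$;
\item[(A3)] $P_n$ is irreducible and aperiodic on $G_n$ for all large $n$.
\end{enumerate}
\end{defn}

We write $N\in\{n,n+1\}$ for the number of active gaps. A contact is active if it lies in an active gap, so the only inactive contacts are those containing $0^-$ in an open shuffle. Condition (A2) says that two faces separated by a cut are not put back together in the same step.

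For fixed $\rho$, a step permutes the lengths of the packets. It therefore maps the set of $k$ random cuts bijectively to a set of $k$ active gaps at which the pieces now meet, which we call \emph{junctions}. Cutting at the junctions and applying $\rho^{-1}$ undoes the step. By (A1) the matrix $P_n$ is symmetric, and its stationary distribution is the uniform distribution $\pi_n$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c|l}
Shuffle & $q$ & Type & $k$ & Rule\\\hline
Signed reversal & 2 & closed & 2 & turn the packet over\\
Signed (burnt) pancake & 2 & open & 1 & turn the packet over\\
Borel--Ch\'eron & 1 & open & 2 & exchange the two packets\\
Block transposition & 1 & closed & 3 & exchange the two packets
\end{tabular}
\caption{Four admissible shuffles.}\label{tab:examples}
\end{table}

The shuffles in Table~\ref{tab:examples} clearly satisfy (A1) and (A2). They are irreducible because signed prefix reversals generate the signed permutations \cite{GP}, and the moves of the last two generate the symmetric group. Period two would require a homomorphism $G_n\to\{\pm1\}$ sending every move to $-1$. But every such homomorphism is trivial on the move which turns over the top four cards ($q=2$), or which takes the third card to the top ($q=1$). The ordinary reversal and pancake shuffles are obtained from the signed ones by ignoring which way up the cards lie.

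Let $d_n(t)=\|P_n^t(\id,\cdot)-\pi_n\|_{\TV}$, where total variation distance is half of the $\ell^1$ distance. Relabelling the cards (which for $q=2$ includes interchanging the names of faces) commutes with $P_n$, so the starting arrangement is immaterial.

\begin{defn}
The shuffle has a \emph{cutoff} at time $t_n$ with \emph{window} $w_n=o(t_n)$ if
\[
\lim_{c\to-\infty}\liminf_{n\to\infty}d_n(\lfloor t_n+cw_n\rfloor)=1
\qquad\text{and}\qquad
\lim_{c\to\infty}\limsup_{n\to\infty}d_n(\lfloor t_n+cw_n\rfloor)=0 .
\]
\end{defn}

Our main result gives the cutoff, and also describes the law of the deck throughout the window. Let $F(x)$ be the number of active contacts that $x$ shares with $\id$.

\begin{thm}\label{thm:main}
Let $P_n$ be an admissible cut-and-paste shuffle with $k$ random cuts. Fix $c\in\mathbb R$, put $a=e^{-c}$, and let $t=t_n$ be integers with $t=\frac nk(\log n+c+o(1))$. Then, as $n\to\infty$,
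\begin{gather}
\sum_{x\in G_n}\bigl|P_n^t(\id,x)-e^{-a}(1+qa)^{F(x)}\pi_n(x)\bigr|\to0,\label{eq:density}\\
d_n(t)\to\bigl\|\Poi(1/q+a)-\Poi(1/q)\bigr\|_{\TV}.\label{eq:profile}
\end{gather}
In particular, $P_n$ has a cutoff at time $(n/k)\log n$ with window $n$.
\end{thm}

Thus random reversals and the Borel--Ch\'eron shuffle have a cutoff at $\frac12n\log n$, and the pancake shuffle at $n\log n$; the unsigned shuffles are treated in Theorem~\ref{thm:unsigned}. Profiles of this Poisson form were found for random transpositions by Teyssier \cite{Teyssier} and for star transpositions by Nestoridi \cite{Nestoridi}, in both cases from an exact diagonalisation.

From now on the shuffle is admissible and $n$ is large. The letter $C$ denotes constants that do not depend on $n$, and norms and inner products are taken with respect to $\pi=\pi_n$. Let $1=\lambda_1>\lambda_2\ge\cdots$ be the eigenvalues of $P_n$, and let $\Dir(f)=\langle f,(I-P_n)f\rangle$. We shall use the following form of the classical $\ell^2$ bound.

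\begin{lemma}\label{lem:l2}
Let $\Pi$ be the orthogonal projection onto the eigenfunctions of $P_n$ with eigenvalue greater than $\tau$. Then for every function $g$,
\[
\|\Pi P_n^tg\|_2^2\le\|g\|_1^2\sum_{\lambda_i>\tau}\lambda_i^{2t}.
\]
\end{lemma}

\begin{proof}
By convexity it suffices to take $g=\ind_x/\pi(x)$. The left side is then $\sum_{\lambda_i>\tau}\lambda_i^{2t}\phi_i(x)^2$, where the $\phi_i$ are orthonormal eigenfunctions. Relabelling shows that this does not depend on $x$, so it equals its average over $x$.
\end{proof}

Our treatment of the eigenvalues uses a recursion on the size of the deck, as does the analysis of the one-sided transposition shuffle by Bate, Connor and Matheau-Raven \cite{BCM}, which in turn develops an idea of Dieker and Saliola \cite{DiS}. In \cite{BCM} the shuffles on two consecutive deck sizes are related by an operator that adds a card. The commutation relation for this operator lifts eigenvectors from the smaller deck to the larger, and so replaces Fourier analysis for a walk that is not constant on conjugacy classes.

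Here we add a \emph{contact} instead of a card. While an active contact $e$ remains uncut its two cards move as one, and we see the same shuffle on $n-1$ cards. Let $\Phi_e$ take a function on this smaller deck, view it as a function on the arrangements containing $e$, and extend it by zero. Since $e$ is cut with probability $k/N$,
\begin{equation}\label{eq:lift}
P_n\Phi_e-\Bigl(1-\frac kN\Bigr)\Phi_eP_{n-1}=R_e ,
\end{equation}
where $R_eg$ vanishes on arrangements containing $e$, and accounts for the steps that create $e$. If $R_e$ were zero, each lift would multiply an eigenvalue by $1-k/N$. It is not zero, so unlike \cite{BCM} we obtain inequalities rather than a formula, but they are sharp enough to give the limit profile.

Call a set $S$ of active contacts \emph{feasible} if some arrangement contains it, and write $\ind_S$ for the indicator of such arrangements. Lifting the constant function $j$ times produces the space
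\[
V_j=\mathrm{span}\{\ind_S: S\text{ feasible},\ |S|=j\}.
\]
Let $X$ have law $\pi$, let $e_1,\dots,e_N$ be its active contacts in uniformly random order, and set
\[
S_i=\{e_1,\dots,e_i\},\qquad f_i=\E[f(X)\mid S_i].
\]
The two results on which the eigenvalue analysis rests are as follows; both are proved in the Appendix.

\begin{thm}\label{thm:gap}
Let $\gamma_N=1-\lambda_2$ be the spectral gap of the shuffle with $N$ active gaps. For all large $N$,
\[
\gamma_N\ge\frac kN\bigl(1-CN^{-1/2}\bigr).
\]
\end{thm}

\begin{lemma}\label{lem:levels}
Let $j\ge1$ and $3\le m\le N-j$. If $f$ is orthogonal to $V_{j-1}$, then
\[
\E f_{N-m}^2\le\exp\Bigl(-\frac jN(m-2-2\log m)\Bigr)\|f\|_2^2 .
\]
\end{lemma}

The proof of Lemma~\ref{lem:levels} is the local-to-global argument for down-up walks of Kaufman and Oppenheim \cite{KO} and Alev and Lau \cite{AL}, applied to feasible sets of contacts. (See \cite{Robertson} for a recent use of such methods for switch chains.) The proof of Theorem~\ref{thm:gap} starts from a recursion of the kind used by Carlen, Carvalho and Loss \cite{CCL}. That recursion alone loses a constant factor, which we recover using \eqref{eq:lift}.

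Section~\ref{sec:upper} combines these two results to bound the eigenvalues, and from them the distance to equilibrium. Section~\ref{sec:lower} proves a matching lower bound and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:unsigned} passes to unsigned shuffles, including Durrett's.

\section{Upper Bound}\label{sec:upper}

\subsection{Eigenvalue Analysis}

We first record what happens when several contacts are protected from cutting. Let $S$ be feasible with $|S|=i\le n$. Gluing along $S$ leaves a circle of $n-i+1$ blocks. Regard the block containing card $0$ as the new card $0$, and fix a reference orientation of the other blocks. This identifies the arrangements containing $S$ with $G_{n-i}$, so that
\begin{equation}\label{eq:piS}
\pi(S):=\E\ind_S=\frac{|G_{n-i}|}{|G_n|}.
\end{equation}
In particular every contact has probability $p=1/(qn)$. Each arrangement has $N$ active contacts, so there are $qnN$ active contacts in all.

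\begin{example}
Cutting $(1,2,3,4,5)$ at gaps $1$ and $4$ and turning the packet over gives $(1,-4,-3,-2,5)$. The contacts $\{1^-,2^+\}$ and $\{4^-,5^+\}$ are replaced by $\{1^-,4^-\}$ and $\{2^+,5^+\}$. The contact $\{2^-,3^+\}$ survives, and gluing along it turns this step into a signed reversal of a deck of four blocks.
\end{example}

For $i\le N-k$, let $P^S$ be the shuffle conditioned not to cut any contact of $S$. Under the identification above it is $P_{n-i}$, which has $N-i$ active gaps. Write $\langle\cdot,\cdot\rangle_S$ for the inner product under the uniform distribution on arrangements containing $S$.

\begin{lemma}\label{lem:average}
For $i\le N-k$ we have $\langle f,P_nf\rangle=\E\langle f,P^{S_i}f\rangle_{S_i}$. Consequently
\begin{equation}\label{eq:average}
\Dir(f)\ge\gamma_{N-i}\bigl(\|f\|_2^2-\E f_i^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Protect $i$ uniformly chosen active gaps, and then choose $k$ cuts uniformly from the others. The resulting set of cuts is uniform among all $k$-sets of active gaps. Also, given $S_i$, the arrangement $X$ is uniform among those containing $S_i$. This proves the identity. Applying the Poincar\'e inequality for each $P^{S_i}$ gives \eqref{eq:average}.
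\end{proof}

\begin{corollary}\label{cor:negative}
The eigenvalues of $P_n$ are bounded away from $-1$, uniformly for large $n$.
\end{corollary}

\begin{proof}
By (A3) there is an $n_0$ for which $-1$ is not an eigenvalue of $P_{n_0}$. Taking $i=n-n_0$ in Lemma~\ref{lem:average} shows that the least eigenvalue of $P_n$ is at least that of $P_{n_0}$.
\end{proof}

The spaces $V_j$ are nested, because $\sum_{e\notin S}\ind_{S\cup\{e\}}=(N-|S|)\ind_S$, the sum being over active $e$. Their dimensions satisfy
\begin{equation}\label{eq:dim}
\dim V_j\le\frac{(qnN)^j}{j!}.
\end{equation}
We can now show that, for the purpose of an upper bound, each lift costs almost the full $k/N$ predicted by \eqref{eq:lift}.

\begin{lemma}\label{lem:eig}
There are constants $C_1,\delta_0>0$ such that, if $1\le j\le\delta_0N$ and $i>\dim V_{j-1}$, then
\[
1-\lambda_i\ge\frac{kj}N\Bigl(1-C_1(j/N)^{1/4}\Bigr).
\]
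\end{lemma}

\begin{proof}
By the min-max principle it suffices to prove this lower bound for $\Dir(f)$, where $f$ is a unit vector orthogonal to $V_{j-1}$. Take $m=\lceil(N/j)^{1/2}\rceil$. If $\delta_0$ is small, then $m$ is large enough for Theorem~\ref{thm:gap} to apply, and $m\le N-j$. Put $z=\frac jN(m-2-2\log m)$, so that $0\le z\le2(j/N)^{1/2}$. By \eqref{eq:average}, Theorem~\ref{thm:gap} and Lemma~\ref{lem:levels},
\[
\Dir(f)\ge\frac km\bigl(1-Cm^{-1/2}\bigr)(1-e^{-z})
\ge\frac{kj}N\bigl(1-Cm^{-1/2}\bigr)\Bigl(1-\frac{2+2\log m}m\Bigr)(1-z).
\]
Each of the three error terms is $O((j/N)^{1/4})$.
\end{proof}

\subsection{Upper Bound Analysis}

Decrease $\delta_0$ so that $C_1\delta_0^{1/4}\le1/12$, and put $J=\lfloor\delta_0N\rfloor$. By Corollary~\ref{cor:negative} and Lemma~\ref{lem:eig} there is a constant $\varepsilon_0\in(0,1)$ such that $|\lambda_i|\le1-\varepsilon_0$ for all $i>\dim V_{J-1}$, and such that no eigenvalue is less than $-1+\varepsilon_0$. Call an eigenvalue \emph{large} if it exceeds $1-\varepsilon_0$, and \emph{small} otherwise. Let $\Pi$ be the projection onto the eigenfunctions with large eigenvalues.

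Write $X_t$ for the shuffle started at $\id$, and $\mu_t=P_n^t(\id,\cdot)/\pi$ for its density. We bound $\Pi\mu_t$ in $L^2$ and $(I-\Pi)\mu_t$ in $L^1$. Throughout, $t$ and $a$ are as in Theorem~\ref{thm:main}.

\subsubsection*{Large eigenvalues}

Group the eigenvalues according to the value of $j$ for which $\dim V_{j-1}<i\le\dim V_j$. Since $2tk/N=2\log n+2c+o(1)\le3\log n$, Lemma~\ref{lem:eig} and \eqref{eq:dim} give
\[
\sum_{\lambda_i\text{ large}}\lambda_i^{2t}
\le1+\sum_{j=1}^J\frac1{j!}\Bigl[(qa^2+o(1))\,n^{3C_1(j/N)^{1/4}}\Bigr]^j,
\]
where the $o(1)$ does not depend on $j$. For $j\le\sqrt n$ the square bracket tends to $qa^2$ uniformly. For $\sqrt n<j\le J$ it is $O(n^{1/4})$, while $j!\ge(\sqrt n/e)^j$, so these terms have a vanishing sum. With Lemma~\ref{lem:l2} we conclude that
\begin{equation}\label{eq:large}
\limsup_{n\to\infty}\|\Pi\mu_t\|_2^2\le\limsup_{n\to\infty}\sum_{\lambda_i\text{ large}}\lambda_i^{2t}\le e^{qa^2}.
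\end{equation}

\subsubsection*{Small eigenvalues}

There are too many small eigenvalues for the bound $1-\varepsilon_0$ to be used directly. We first run the shuffle for $O(n)$ steps, after which its density is much smaller than $n!$ outside an unlikely set. The proof uses the breakpoint graph of Bafna and Pevzner \cite{BP}; see \cite{BD} for its use in comparing reversals with transpositions.

\begin{lemma}\label{lem:burn}
For each $\delta>0$ there is an integer $A$ such that $\Prob\bigl(\mu_{An}(X_{An})>n^{2\delta n}\bigr)\to0$.
\end{lemma}

\begin{proof}
Let $\M(x)$ be the set of contacts of $x$, a perfect matching of the $2n+2$ faces, and put $\M_0=\M(\id)$. The union of $\M_0$ and $\M(x)$ consists of alternating cycles, which we call \emph{loops}; a shared contact forms a loop by itself. Let $\cyc(x)$ be the number of loops. We claim that
\begin{equation}\label{eq:cyc}
\mu_s(x)\le C^s(2n+2)^{\cyc(x)}\qquad\text{for all }s\ge0 .
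\end{equation}

Define an \emph{instruction} to be a list of faces $u_1,\dots,u_k$ together with a pairing of the symbols $1,1',\dots,k,k'$. In the open case we also put $u_0=0^-$ and include the symbols $0,0'$. An instruction can be applied to any perfect matching of the faces in which the $u_i$ lie in different pairs. It deletes these pairs, and re-pairs the $u_i$ and their former partners $u_i'$ as the symbols dictate. There are at most $C\binom Nk$ instructions. Every step of the shuffle is carried out by an instruction that identifies its set of cuts. Hence
\[
\Prob(X_s=x)\le\binom Nk^{-s}D_s(\M(x)),
\]
where $D_s(\M)$ is the number of sequences of $s$ instructions that take $\M_0$ to $\M$.

Let $H$ be the group of permutations of the faces which preserve $\M_0$ and fix $0^-$. It has order $2^nn!\ge|G_n|$, and $D_s$ is constant on its orbits. An element of $H$ which also preserves $\M(x)$ is determined by the image of one face from each loop. So the orbit of $\M(x)$ has at least $|G_n|(2n+2)^{-\cyc(x)}$ elements. Since $\sum_\M D_s(\M)\le C^s\binom Nk^s$, this proves \eqref{eq:cyc}.

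It remains to find $A$ such that $\cyc(X_{An})\le\delta n$ with probability tending to one. Choose integers $A,L$ with $e^{-A/2}+1/L<\delta/2$. The \emph{length} of a loop or path is the number of contacts of $\M_0$ on it. Call it \emph{short} if its length is at most $L$, and let $Z_s$ be the number of short loops of $X_s$. Then $\cyc(X_s)\le Z_s+(n+1)/L$ and $|Z_{s+1}-Z_s|\le k+1$.

A step deletes at most $k+1$ contacts, which breaks the loops through them into paths, and then joins up these paths. Call the step \emph{good} if every short path comes from a loop that was cut only once. If a step is not good, then two of its cuts lie within distance $L$ on a loop, and at least one of the two is random. Given the past, this has probability at most $CL/n$.

In a good step, every newly formed short loop is made from whole short loops. It needs at least two of them, since by (A2) the two ends of a loop that was cut once are not rejoined. Thus $Z_s$ does not increase, and it decreases if some short loop is cut. All but at most one of the short loops contain an active contact of $X_s$, so a short loop is cut with probability at least $(Z_s-1)/N$. Therefore
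\[
Z_{s+1}\le\Bigl(1-\frac1N\Bigr)Z_s+\frac{CL}n+\xi_{s+1},
\]
where the $\xi_s$ are martingale differences bounded by $2(k+1)$. Iterating gives
\[
Z_{An}\le(n+1)e^{-A/2}+CL+\sum_{s=1}^{An}\Bigl(1-\frac1N\Bigr)^{An-s}\xi_s .
\]
The last sum has mean zero and variance $O(n)$, so Chebyshev's inequality completes the proof.
\end{proof}

Apply Lemma~\ref{lem:burn} with $\delta=\varepsilon_0/(4k)$, and put $s=An$. We may write $\mu_s=g+b$, where $g,b\ge0$, $g\le n^{2\delta n}$ and $\|b\|_1\to0$. Then $\|g\|_2\le n^{\delta n}$, and
\[
(I-\Pi)\mu_t=(I-\Pi)P_n^{t-s}g+P_n^{t-s}b-\Pi P_n^{t-s}b .
\]
Since $t-s\ge(n/2k)\log n$, the first term has $L^2$ norm at most $(1-\varepsilon_0)^{t-s}n^{\delta n}\to0$. The second has $L^1$ norm $\|b\|_1$. The third has $L^2$ norm $O(\|b\|_1)$, by Lemma~\ref{lem:l2} and by \eqref{eq:large} with $c-kA$ in place of $c$. Hence
\begin{equation}\label{eq:small}
\|(I-\Pi)\mu_t\|_1\to0 .
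\end{equation}
The constant function is an eigenfunction with a large eigenvalue, so \eqref{eq:large} and \eqref{eq:small} already give the upper bound $\limsup d_n(t)\le\frac12(e^{qa^2}-1)^{1/2}$.

\section{Lower Bound}\label{sec:lower}

By time $t$, about $N(1-k/N)^t\approx a$ of the original active contacts have never been cut. This coupon-collecting effect, which is also behind the lower bound in \cite{Durrett}, suggests that $F$ detects all of the remaining order in the deck. We confirm this by showing that one function of $F$ is so well correlated with $\mu_t$ that it accounts for the whole of \eqref{eq:large}.

We first need the law of $F$ at equilibrium. By \eqref{eq:piS},
\[
\E_\pi\binom Fj=\binom Nj\frac{|G_{n-j}|}{|G_n|}\qquad(j\le n).
\]
This tends to $q^{-j}/j!$ for fixed $j$. It is at most $(j+1)/j!$, a bound which also holds for $j=n+1$. Therefore
\begin{equation}\label{eq:pgf}
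\E_\pi z^F\to e^{(z-1)/q}\qquad\text{locally uniformly in }z\in\mathbb R .
\end{equation}
In particular $F$ converges in law to $\Poi(1/q)$, and the function $h=e^{-a}(1+qa)^F$ satisfies
\begin{equation}\label{eq:hnorm}
\|h\|_2^2\to e^{qa^2}.
\end{equation}

\begin{lemma}\label{lem:corr}
We have $\liminf_{n\to\infty}\langle\Pi\mu_t,h\rangle\ge e^{qa^2}$.
\end{lemma}

\begin{proof}
Put $y=qa$. For any set $S$ of active contacts, feasible or not, let $\psi_S=\prod_{e\in S}(\ind_e-p)$. Define
\[
T(x,x')=\prod_{e\text{ active}}\Bigl(1+y(\ind_e(x)-p)(\ind_e(x')-p)\Bigr)=\sum_Sy^{|S|}\psi_S(x)\psi_S(x').
\]
Sorting the $qnN$ factors according to whether $e$ lies in both, one or neither of the two arrangements, we find that
\[
T(\id,\cdot)=\bigl(1+y(1-p)^2\bigr)^F\bigl(1-yp(1-p)\bigr)^{2(N-F)}\bigl(1+yp^2\bigr)^{qnN-2N+F}=A_nB_n^F,
\]
where $A_n\to e^{-y/q}=e^{-a}$ and $B_n\to1+qa$. By \eqref{eq:pgf}, $\|T(\id,\cdot)-h\|_2\to0$. As $\|\Pi\mu_t\|_2$ is bounded, we may replace $h$ by $T(\id,\cdot)$.

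The matrix $W=\Pi P_n^t$ is positive semidefinite, because large eigenvalues are positive. Both $W$ and $T$ are invariant under relabelling, so we may average over the starting arrangement:
\begin{equation}\label{eq:trace}
\langle\Pi\mu_t,T(\id,\cdot)\rangle=\sum_{x,x'}\pi(x)W(x,x')T(x,x')=\sum_Sy^{|S|}\langle\psi_S,W\psi_S\rangle .
\end{equation}
Every term on the right is non-negative.

Fix $j$, and let $S$ be feasible of size $j$. Then $\psi_S=\sum_{S'\subseteq S}(-p)^{j-|S'|}\ind_{S'}$, and $\pi(S')=p^{|S'|}(1+O(1/n))$. Moreover $\Dir(\ind_{S'})\le\pi(S')k|S'|/N$, since $S'$ can be lost only by cutting one of its contacts. The triangle inequalities for $\|\cdot\|_2$ and $\Dir^{1/2}$ give
\[
\|\psi_S\|_2^2=\pi(S)\bigl(1+O(n^{-1/2})\bigr),\qquad
\frac{\Dir(\psi_S)}{\|\psi_S\|_2^2}\le\frac{kj}N\bigl(1+O(n^{-1/2})\bigr).
\]
On $[-1,1]$ we have $\lambda^t\ind[\lambda>1-\varepsilon_0]\ge\max(\lambda,0)^t-(1-\varepsilon_0)^t$, and the right side is convex. Jensen's inequality for the spectral measure of $\psi_S$ yields
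\[
\frac{\langle\psi_S,W\psi_S\rangle}{\|\psi_S\|_2^2}\ge\Bigl(1-\frac{kj}N-O(n^{-3/2})\Bigr)^t-(1-\varepsilon_0)^t=(1+o(1))\Bigl(\frac an\Bigr)^j,
\]
uniformly in $S$. The sum of $\pi(S)$ over feasible sets of size $j$ is $\binom Nj\sim n^j/j!$. These sets therefore contribute at least $(ya)^j/j!-o(1)$ to \eqref{eq:trace}. Sum over $j\le j_0$, let $n\to\infty$, and then let $j_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:large}, \eqref{eq:hnorm} and Lemma~\ref{lem:corr},
\[
\|\Pi\mu_t-h\|_2^2=\|\Pi\mu_t\|_2^2-2\langle\Pi\mu_t,h\rangle+\|h\|_2^2\to0 .
\]
Together with \eqref{eq:small} this gives $\|\mu_t-h\|_1\to0$, which is \eqref{eq:density}. Since $h$ is bounded in $L^2$, it follows that
\[
d_n(t)\to\tfrac12\E\bigl|e^{-a}(1+qa)^Y-1\bigr|,\qquad Y\sim\Poi(1/q).
\]
The function $j\mapsto e^{-a}(1+qa)^j$ is the density of $\Poi(1/q+a)$ with respect to $\Poi(1/q)$, so this is \eqref{eq:profile}. The limit tends to $0$ as $c\to\infty$ and to $1$ as $c\to-\infty$.
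\end{proof}

\section{Unsigned Shuffles}\label{sec:unsigned}

Now let $q=2$, and suppose that we observe only the order of the cards and not which way up they lie. Write $\bar x$ for the permutation underlying $x$, and $\bar d_n(t)$ for the total variation distance between the law of $\bar X_t$ and the uniform distribution on permutations. Ignoring the signs does not move the cutoff, but it does change the profile.

\begin{thm}\label{thm:unsigned}
For an admissible shuffle with $q=2$, and with $t$ and $a$ as in Theorem~\ref{thm:main},
\[
\bar d_n(t)\to\bigl\|\Poi(2+a)-\Poi(2)\bigr\|_{\TV}.
\]
\end{thm}

\begin{proof}
By \eqref{eq:density}, the density of $\bar X_t$ is within $o(1)$ in $L^1$ of $\bar h=\E[h(X)\mid\bar X]$, where $X\sim\pi$. Let $\bar F$ be the number of $i\in\{1,\dots,n-1\}$ for which cards $i$ and $i+1$ are neighbours in $\bar X$. With probability $1-O(1/n)$, card $1$ is not on top, card $n$ is not at the bottom, and the pairs counted by $\bar F$ are disjoint. On this event, given $\bar X$, each pair forms the contact $\{i^-,(i+1)^+\}$ independently with probability $1/4$. Thus $F$ is conditionally binomial with parameters $\bar F$ and $1/4$, and
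\[
\bar h=e^{-a}(1+a/2)^{\bar F}.
\]
The same observation and \eqref{eq:pgf} show that $\E w^{\bar F}\to e^{2(w-1)}$ for $w\in[3/4,1]$, so $\bar F$ converges in law to $\Poi(2)$. Finally $\|\bar h\|_2\le\|h\|_2$ is bounded, and we conclude as for Theorem~\ref{thm:main}.
\end{proof}

Table~\ref{tab:times} collects the results for our examples.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c}
Shuffle & Number of steps & $b$\\\hline
Reversal & $\frac12n(\log n+c)$ & $2$\\
Signed reversal & $\frac12n(\log n+c)$ & $1/2$\\
Pancake & $n(\log n+c)$ & $2$\\
Burnt pancake & $n(\log n+c)$ & $1/2$\\
Borel--Ch\'eron & $\frac12n(\log n+c)$ & $1$\\
Block transposition & $\frac13n(\log n+c)$ & $1$
\end{tabular}
\caption{After the stated number of steps, the distance to equilibrium tends to $\|\Poi(b+e^{-c})-\Poi(b)\|_{\TV}$.}\label{tab:times}
\end{table}

\begin{rem}
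Since \eqref{eq:density} holds along every sequence $t=\frac nk(\log n+c+o(1))$, it holds uniformly over any range of $o(n)$ such times. By convexity, both theorems remain true when the number of steps is random, independent of the moves, and equal to $\frac nk(\log n+c)+o(n)$ in probability. This covers continuous time and holding probabilities of order $1/n$, and hence the formulation of the reversal chain in \cite{Durrett}.
\end{rem}

\section*{Appendix: Lifting Analysis}

We prove Lemma~\ref{lem:levels} and Theorem~\ref{thm:gap}. Both use the fact that indicators of different contacts are nearly orthogonal. In the next lemma sums are over all contacts, active or not.

\begin{lemma}\label{lem:gram}
Let $n\ge2$. If $\sum_e\varphi(e)=0$, then
\begin{equation}\label{eq:gram}
\Bigl\|\sum_e\varphi(e)\ind_e\Bigr\|_2^2\le\Bigl(1+\frac2{n-1}\Bigr)p\sum_e\varphi(e)^2 .
\end{equation}
If $f$ has mean zero and $\alpha(e)=\E[f(X)\mid e\in X]$, then
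\begin{equation}\label{eq:dual}
p\sum_e\alpha(e)^2\le\Bigl(1+\frac2{n-1}\Bigr)\|f\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
For a contact $e$, let $\bar e$ be the contact formed by the opposite faces of the same two cards. Distinct contacts $e,e'$ can occur together unless they share a face or $e'=\bar e$. When they can, they do so with probability $p/(q(n-1))$, by gluing.

Let $B$ be the incidence matrix of faces against contacts, let $O$ be the permutation matrix of $e\mapsto\bar e$, and let $\mathbf J$ be the all-ones matrix. The adjacency matrix of the relation of sharing a face is $B^TB-2I$. So the adjacency matrix of the relation of being able to occur together is
\[
\mathbf J-I-(B^TB-2I)-O=\mathbf J+I-O-B^TB .
\]
On vectors with zero sum its quadratic form is at most $2\sum_e\varphi(e)^2$. This gives \eqref{eq:gram}.

Since $\sum_e\ind_e$ is constant, we have $\sum_e\alpha(e)=0$. Now $p\sum_e\alpha(e)^2=\langle f,\sum_e\alpha(e)\ind_e\rangle$, and \eqref{eq:dual} follows from \eqref{eq:gram} and the Cauchy--Schwarz inequality.
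\end{proof}

Equip the feasible sets of size $i$ with the law of $S_i$. The \emph{adding operator} $U$ and the \emph{removing operator} $D$ are
\[
(Ug)(S)=\frac1{|S|}\sum_{e\in S}g(S\setminus\{e\}),\qquad
(Dg)(S)=\E[g(S_i)\mid S_{i-1}=S].
\]
They are adjoint to one another. Given $S_i$, the set $S_{i-1}$ is independent of $X$, so $Df_i=f_{i-1}$. The next result is an approximate commutation relation between $U$ and $D$, in the form used in \cite{KO,AL}.

\begin{lemma}\label{lem:commute}
Let $2\le i\le N-2$, and put $\epsilon_i=2/((N-i)(N-i+1))$. For any function $g$ on feasible sets of size $i-1$,
\[
\|Ug\|^2\le\|g\|^2-\frac{i-1}i(1-\epsilon_i)\bigl(\|g\|^2-\|Dg\|^2\bigr).
\]
\end{lemma}

\begin{proof}
Expanding the square gives
\begin{equation}\label{eq:expand}
\|Ug\|^2=\frac1i\|g\|^2+\frac{i-1}i\,\E\bigl[g(S_{i-2}\cup\{e_{i-1}\})\,g(S_{i-2}\cup\{e_i\})\bigr].
\end{equation}
Condition on $S_{i-2}=S$ and glue along $S$. The glued deck has $m=N-i+2$ active gaps and at least $m-1$ cards, and $e_{i-1},e_i$ are two distinct, uniformly chosen active contacts of a uniform arrangement of it. Put $\varphi(e)=g(S\cup\{e\})-(Dg)(S)$ on its active contacts, and $\varphi=0$ on the others. All contacts are equally likely, so $\varphi$ has zero sum. With expectations conditional on $S$, \eqref{eq:gram} reads
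\[
m\,\E\varphi(e_i)^2+m(m-1)\,\E\varphi(e_{i-1})\varphi(e_i)\le\Bigl(1+\frac2{m-2}\Bigr)m\,\E\varphi(e_i)^2 .
\]
Hence $\E\varphi(e_{i-1})\varphi(e_i)\le\epsilon_i\E\varphi(e_i)^2$. Averaging over $S$, we see that the expectation in \eqref{eq:expand} is at most $\|Dg\|^2+\epsilon_i(\|g\|^2-\|Dg\|^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:levels}]
Put $\sigma_j=1$, and $\sigma_i=\frac{i-1}i(1-\epsilon_i)\sigma_{i-1}$ for $j<i\le N-2$. We claim that
\begin{equation}\label{eq:ladder}
\|f_{i-1}\|^2\le(1-\sigma_i)\|f_i\|^2\qquad(j\le i\le N-2).
\end{equation}
For $i=j$ this holds because orthogonality to $V_{j-1}$ means that $f_{j-1}=0$. If it holds for $i-1$, then Lemma~\ref{lem:commute} with $g=f_{i-1}$ gives $\|Uf_{i-1}\|^2\le(1-\sigma_i)\|f_{i-1}\|^2$. Since
\[
\|f_{i-1}\|^2=\langle f_{i-1},Df_i\rangle=\langle Uf_{i-1},f_i\rangle\le\|Uf_{i-1}\|\,\|f_i\|,
\]
the claim follows for $i$.

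The sum of the $\epsilon_l$ telescopes, so
\[
\sigma_i=\frac ji\prod_{l=j+1}^i(1-\epsilon_l)\ge\frac jN\Bigl(1-\frac2{N-i}\Bigr).
\]
Multiply \eqref{eq:ladder} over $N-m<i\le N-2$, and use $\|f_{N-2}\|\le\|f\|_2$ together with $\sum_{d=2}^{m-1}(1-2/d)\ge m-2-2\log m$.
\end{proof}

We turn to the spectral gap, for which we must control the remainder in \eqref{eq:lift}. The \emph{location} of a card is its position together with, if $q=2$, its orientation. Let $\Lambda$ be the set of $qn$ locations. Call a contact \emph{inner} if it does not involve card $0$.

For an active contact $e$, start the shuffle from a uniform arrangement containing $e$, condition the first step to cut $e$, and make one further step. Let $\kappa_e$ be the density of the result with respect to $\pi$. By invariance under relabelling, $\kappa_e$ depends only on the locations of the one or two cards, other than card $0$, that form $e$.

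\begin{lemma}\label{lem:spread}
For every active contact $e$ we have $\kappa_e\le C$.
\end{lemma}

\begin{proof}
We must show that each pair of locations has probability $O(n^{-2})$ when $e$ is inner, and that each location has probability $O(n^{-1})$ otherwise. A bound of this kind is preserved by a further step, which acts on locations by an independent random bijection. Recall that, given $\rho$, the junctions form a uniform $k$-set of active gaps.

Suppose that $e$ is inner. Then the first step is distributed as an unconditioned step with one of its $k$ random cuts marked uniformly, given that the marked cut is not at gap $0$ or $n$. The latter event has probability at least $1/2$. Fix $\rho$, the rank of the marked cut among the cuts, and which face of $e$ is uppermost. By (A2) there are two possibilities.

First, the two faces may go to two different junctions of prescribed ranks. The probability that these junctions are at two given gaps is $O(n^{-2})$, as required.

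Second, the shuffle may be open, with one face going to the top of the deck and the other to a junction. After the first step the latter has any given location with probability $O(1/n)$. By (A2), the second step sends the top face to a junction, and so to any given location with probability $O(1/n)$. The two steps are independent, so the joint probability is again $O(n^{-2})$.

Now suppose that $e=\{u,0^+\}$. The last cut and the last junction are then at gap $n$, and the other junctions form a uniform $(k-1)$-set of the remaining active gaps. By (A2) the face $u$ goes either to one of these other junctions, or to the top of an open deck, from where the second step sends it to a junction. In both cases each location has probability $O(1/n)$. The case $e=\{0^-,u\}$ arises only for closed shuffles, and is symmetric to this one.
\end{proof}

\begin{lemma}\label{lem:bessel}
Let $d\in\{1,2\}$. Consider a uniformly bounded family of functions on $\Lambda^d$, each of which sums to zero over each of its variables separately. Evaluate each at the locations of some $d$ distinct cards, using any set of $d$ cards at most four times, to obtain functions $g_1,g_2,\dots$ on $G_n$. Then $\sum_l\langle f,g_l\rangle^2\le C\|f\|_2^2$ for all $f$.
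\end{lemma}

\begin{proof}
Suppose that $g_l$ and $g_{l'}$ have $d-w$ cards in common, and call the other $2w$ cards private. Their inner product is $O(n^{-d-w})$ times the sum of $g_lg_{l'}$ over all assignments of locations with distinct positions to the $d+w$ cards. By M\"obius inversion on set partitions, this sum is a fixed linear combination of sums in which positions agree within each block of a partition and are otherwise unrestricted.

If some private card is a block by itself, such a sum vanishes. Otherwise there are at most $(d-w)+w=d$ blocks, and the sum is $O(n^d)$. Hence $\langle g_l,g_{l'}\rangle=O(n^{-w})$. For each $l$ there are $O(n^w)$ such indices $l'$. The Gram matrix therefore has bounded absolute row sums, and so bounded norm.
\end{proof}

We can now show that an eigenfunction which decays appreciably more slowly than a single contact is almost orthogonal to the lifts $\Phi_e1=\ind_e$.

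\begin{lemma}\label{lem:theta}
Let $f$ be a unit eigenfunction of $P_n$ with eigenvalue $1-\gamma$, where $\gamma=(1-\eta)k/N$ and $0<\eta<1$. With $\alpha$ as in Lemma~\ref{lem:gram},
\[
\theta:=p\sum_{e\text{ active}}\alpha(e)^2\le\frac C{\eta\sqrt n}.
\]
\end{lemma}

\begin{proof}
Note that $f$ has mean zero. For active $e$, start from a uniform arrangement containing $e$, and let $\beta(e)$ be the mean of $f$ after one step conditioned to cut $e$. A step conditioned not to cut $e$ preserves the starting distribution. So applying \eqref{eq:lift} to the constant function and taking the inner product with $f$ gives
\[
(1-\gamma)\alpha(e)=\Bigl(1-\frac kN\Bigr)\alpha(e)+\frac kN\beta(e),
\]
that is, $\beta(e)=\eta\alpha(e)$. One more step multiplies the mean of $f$ by $1-\gamma$. Hence
\begin{equation}\label{eq:alphakappa}
\eta(1-\gamma)\theta=p\sum_{e\text{ active}}\alpha(e)\langle f,\kappa_e\rangle .
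\end{equation}

For an inner contact $e=\{u,v\}$, regard $\kappa_e$ as a function on $\Lambda^2$, equal to zero when the two positions coincide. By averaging over each variable, decompose it as
\[
\kappa_e=\text{constant}+\chi_u+\chi_v+\chi_e .
\]
Here $\chi_u$ and $\chi_v$ each depend on one location and have zero sum, while $\chi_e$ has zero sum in each variable. The relabellings that fix $u$ act transitively on the inner contacts containing $u$, so $\chi_u$ does not depend on $v$. All of these functions are bounded, by Lemma~\ref{lem:spread}.

Every arrangement has exactly one contact containing $u$, so $\sum_{e\ni u}\alpha(e)=0$. We use this to move the terms $\langle f,\chi_u\rangle$ from the inner contacts to the remaining ones. The right side of \eqref{eq:alphakappa} becomes $p\sum_e\alpha(e)\omega(e)$, summed over all contacts, where
\[
\omega(e)=
\begin{cases}
\langle f,\chi_e\rangle&\text{if $e$ is inner},\\
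\langle f,\kappa_e-1\rangle-\langle f,\chi_u\rangle&\text{if $e=\{u,0^\pm\}$ is active},\\
-\langle f,\chi_u\rangle&\text{if $e=\{u,0^-\}$ is inactive}.
\end{cases}
\]
Lemma~\ref{lem:bessel} gives $\sum_e\omega(e)^2\le C$. By \eqref{eq:dual} and the Cauchy--Schwarz inequality, $p\sum_e\alpha(e)\omega(e)\le Cp^{1/2}$. Since $1-\gamma\ge1/2$ for large $n$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $f$ be a unit eigenfunction with eigenvalue $1-\gamma_N$, and define $\theta$ as above. Then $\E f_1^2=\theta/N$, so \eqref{eq:average} gives
\begin{equation}\label{eq:recursion}
\gamma_N\ge\gamma_{N-1}\Bigl(1-\frac\theta N\Bigr).
\end{equation}
By \eqref{eq:dual} and $n\ge N-1$, we always have $\theta\le N/(N-2)$. Hence $\Gamma_N:=(N-2)\gamma_N$ is non-decreasing for large $N$. It is positive by (A3).

For a constant $K$, call $N$ \emph{sharp} if $\gamma_N\ge(k/N)(1-KN^{-1/2})$. By Lemma~\ref{lem:theta}, we can choose $K$ so that $\theta\le1/2$ for every large $N$ that is not sharp. For such $N$, the definition and \eqref{eq:recursion} give
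\begin{equation}\label{eq:growth}
k>\Gamma_N\ge\Gamma_{N-1}\,\frac{N-2}{N-3}\Bigl(1-\frac1{2N}\Bigr)\ge\Gamma_{N-1}\Bigl(1+\frac1{3N}\Bigr).
\end{equation}
Since $\sum1/N$ diverges, \eqref{eq:growth} cannot hold for all large $N$. So infinitely many $N$ are sharp, and by monotonicity $\liminf\Gamma_N\ge k$.

Now take $N$ so large that $\Gamma_{\lfloor N/2\rfloor}\ge0.9k$. If no integer in $(N/2,N]$ were sharp, \eqref{eq:growth} would give $k>\Gamma_N\ge\frac76\cdot0.9k>k$. Hence some $N'\in(N/2,N]$ is sharp, and
\[
\gamma_N\ge\frac{\Gamma_N}N\ge\frac{\Gamma_{N'}}N\ge\frac kN\bigl(1-CN^{-1/2}\bigr).\qedhere
\]
\end{proof}

\end{document}
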